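\documentclass{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{dfn}{Definition}[section]

\newcommand{\Z}{{\mathbb Z}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\F}{{\mathbb F}}
\newcommand{\bbC}{{\mathbb C}}
\newcommand{\bbP}{{\mathbb P}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\cH}{{\mathcal H}}
\newcommand{\cL}{{\mathcal L}}
\newcommand{\cF}{{\mathcal F}}
\DeclareMathOperator{\Isom}{Isom}
\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\RNS}{RNS}
\DeclareMathOperator{\dlog}{dlog}

\begin{document}

\title{Lefschetz Numbers and the Anabelian Conjecture\\ over Complete Fields of Mixed Characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}
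\maketitle

\section*{Introduction}

A hyperbolic curve $X$ over a field $K$ of characteristic zero gives an extension of profinite groups $1\to\Delta_X\to\Pi_X\to G_K\to 1$. For $K$ finite over $\Q_p$, the absolute anabelian conjecture says that $\Pi_X$ determines both $K$ and $X$. Lepage \cite{L23} proved it for curves that satisfy resolution of non-singularities (Definition \ref{defRNS}). Mochizuki and Tsujimura \cite{MT} proved that property, and the conjecture, for all hyperbolic curves over these fields.

These proofs rely on results of Mochizuki \cite{M13} that use local class field theory and Hodge--Tate weights. Neither tool is available over a general valued field. If $K$ is perfectoid, $G_K$ is also the Galois group of a field of characteristic $p$, and it may be just one copy of $\Z_p$ made of wild inertia. For non-discrete valuations, the closest result we know is Tsujimura's \cite{Tsu26}. It treats the relative conjecture in genus $0$, when the value group has no nontrivial $p$-divisible element.

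We show that any nontrivial Galois group suffices. Throughout, valued fields are complete, of rank one and of mixed characteristic $(0,p)$, with $|p|=p^{-1}$. An isomorphism of curves is an isomorphism of schemes lying over an isometric isomorphism of the base fields. We write $\Isom^\Delta$ for the isomorphisms $\Pi_X\to\Pi_{X'}$ that map $\Delta_X$ onto $\Delta_{X'}$, and $\sim$ for conjugacy.

\begin{thm}\label{main}
Let $K,K'$ be valued fields, with $K$ not algebraically closed. Let $X/K$ and $X'/K'$ be hyperbolic curves satisfying resolution of non-singularities. Then
\[\Isom(X,X')\longrightarrow \Isom^\Delta(\Pi_X,\Pi_{X'})/\!\sim\]
is bijective.
\end{thm}

The residue fields and value groups are arbitrary. The statement fails over algebraically closed fields, where $\Pi_X$ depends only on the genus and the number of cusps. The condition on $\Delta$ is automatic over finite extensions of $\Q_p$ \cite[Lem. 1.1.4]{M04}; we do not know whether it always is.

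We also determine which curves satisfy the hypothesis. This question was studied in \cite{Tam04,L13,MT} for residue fields algebraic over $\F_p$. For $X$ over an algebraically closed valued field $C$, let $C_X$ be the smallest closed, algebraically closed subfield over which $X$ has a model. It is the completed algebraic closure of the field of moduli.

\begin{thm}\label{rns}
A hyperbolic curve $X/C$ satisfies resolution of non-singularities if and only if $C_X=C$.
\end{thm}

Hence Theorem \ref{main} applies to \emph{every hyperbolic curve over every closed subfield $K\neq\bbC_p$ of $\bbC_p$}. It has the following consequences.

\begin{cor}\label{gt}
View $G_{\Q_p}\times S_3$ in $\Out(\widehat F_2)$ through its action on $\bbP^1\setminus\{0,1,\infty\}$. If $\alpha\in\Out(\widehat F_2)$ conjugates one nontrivial element of $G_{\Q_p}$ into $G_{\Q_p}$, then $\alpha\in G_{\Q_p}\times S_3$. In particular $G_{\Q_p}$ is malnormal in the Grothendieck--Teichm\"uller group.
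\end{cor}

\begin{cor}\label{temp}
Let $X/C$ and $X'/C'$ be hyperbolic curves over algebraically closed valued fields. Their tempered fundamental groups are isomorphic if and only if their models over $C_X$ and $C_{X'}$ are isomorphic.
\end{cor}

For comparison, \cite{MT} proves that the $p$-adic Grothendieck--Teichm\"uller group is commensurably terminal, and \cite{Tsu21} proves Corollary \ref{temp} in genus $0$ over $\overline\Q_p$.

Section 1 proves Theorem \ref{rns}. It uses Lepage's observation \cite{L13,L23} that zeros of Hodge--Tate forms produce components of positive genus. It also uses a variant of the two-stage patching carried out over $\overline\Q_p$ in \cite{OAI}. The new step is that these forms generate a differential field whose constants define the curve.

Section 2 contains the only use of the Galois action in the reconstruction. As in Nielsen fixed point theory \cite{Jia}, and as in \cite{Tam97} for Frobenius, we consider the Lefschetz numbers of all lifts of one automorphism. They distinguish topological $\Z_p$-torsors from torsors with a nonzero Hodge--Tate form. Section 3 recovers the Berkovich space from this information alone; in \cite{L13,L23} it was recovered from the graphs of stable reductions. Section 4 recovers the function field from splitting radii of torsors, which \cite{L13} uses to study Tate curves.

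\section{Resolution of non-singularities over any field}

Let $C$ be an algebraically closed valued field and $\ell\ne p$ a prime. We identify a curve $X$ with its Berkovich space and write $\overline X$ for its compactification. A \emph{cover} is a finite \'etale cover. For a cover $Y\to X$ and $U\subset X$, the preimage of $U$ is $Y|_U$.

If $Y$ is hyperbolic, $S(Y)$ is the skeleton of its stable model and $V(Y)$ is the set of vertices. We refer to \cite{Duc} for the following facts. The graph $S(Y)$ is connected and contains every arc whose ends it contains. The set $V(Y)$ contains the points of $S(Y)$ of valency at least $3$, and all type 2 points whose residue curve has positive genus. Under a finite map, every point above a point of positive genus has positive genus.

\begin{dfn}[{\cite[Def. 1.1]{L23}}]\label{defRNS}
A hyperbolic curve $X/C$ satisfies \emph{resolution of non-singularities}, written $\RNS(X)$, if each of its type 2 points lies below $V(Y)$ for some cover $Y$. Over other valued fields, the condition is imposed over the completed algebraic closure.
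\end{dfn}

This property is invariant under covers \cite[Prop. 1.1]{L23}.

Fix an isomorphism $\Z_p(1)\simeq\Z_p$, and let $\kappa(f)$ be the Kummer class of a unit $f$. For a smooth analytic curve $U$ there is a $\Z_p$-linear Hodge--Tate map
\[H^1(U,\Z_p)\to H^0(U,\Omega^1),\qquad c\mapsto\omega_c,\]
which is compatible with restriction and has the following properties.
\begin{itemize}
\item One has $\omega_{\kappa(f)}=\dlog f$. On a closed disk contained in an open disk of $U$, every class is a Kummer class \cite[proof of Prop. 1.3]{L23}. So if $\omega_c=0$, then $c$ splits over every open disk.
\item If $U$ is proper, the forms $\omega_c$ span $H^0(U,\Omega^1)$ over $C$. This follows from the Hodge--Tate spectral sequence \cite[Thm. 3.20]{Sch}, since $H^2(U,\cO)=0$.
\end{itemize}
Near a cusp with parameter $u$, the class $c-m\kappa(u)$ is unramified for a unique $m\in\Z_p$. So on an algebraic curve $\omega_c$ is a rational form, and it is regular exactly where $c$ is unramified.

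\begin{lem}\label{simple}
Let $x$ be a simple zero of $\omega_c$, and let $Y_n$ be the torsor $c\bmod p^n$. Every neighborhood of $x$ contains the image of a point of positive genus of some $Y_n$.
\end{lem}

For odd $p$ this is in \cite{L13}; for $p=2$ compare \cite{Obus}.

\begin{proof}
On a small disk around $x$ we have $c=\kappa(\exp u^2)$ for some coordinate $u$, and $Y_n$ is given by $w^{p^n}=\exp u^2$. Putting $v=p^{-n/2}u$ identifies this part of $Y_n$ with an open subset of
\[Z=\{v^2=\log w,\ |w-1|<1\}.\]
These open subsets exhaust $Z$. It is therefore enough to find a point of positive genus on $Z$.

If $p$ is odd, put $w=1+\pi z$ with $\pi^{p-1}=-p$. Above the Gauss point of $|z|\le1$, the residue curve is $y^2=z-z^p$. It has genus $(p-1)/2$.

If $p=2$, let $i^2=-1$, choose $w_0$ with $\log w_0=i/2$, and put $w=w_0(1+s)$. With $Q=1-is+\frac{1+i}2s^2$ we get
\[\log w=\tfrac i2(Q^2+\rho),\qquad \rho=(\tfrac i3-1)s^3+2i\sum_{j\geq5}\frac{(-s)^j}{j}.\]
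Put $s=\sqrt2z$ with $|z|\le 1$. Then $Q$ reduces to $1$, and $\rho/4$ reduces to $az^3+a'z^8$ with $a\neq0$. The substitution $v=\sqrt{i/2}\,Q\,(1+2y)$ gives the residue curve $y^2+y=az^3+a'z^8$, which has genus $1$.
\end{proof}

In the next three statements, $X$ is proper of genus at least $2$.

\begin{dfn}
A point of $X$ is \emph{resolved} if it lies below a point of positive genus of some cover. Among the points of $X(C)$ in the closure of the resolved points, let $P$ be the largest subset without isolated points. It is closed in $X(C)$.
\end{dfn}

\begin{lem}\label{patch}
Let $T\subset P$ be finite, $E$ a cover of $X\setminus T$, and $N$ a neighborhood of $T$. There are an open set $U$ with $X\setminus N\subset U\subset X\setminus T$ and a cover $Y\to X$ such that $E$ splits over $Y|_U$.
\end{lem}
\begin{proof}
We may assume that $E$ is Galois. Around the points $t\in T$, choose disjoint small open disks $D_t\subset N$, each with a coordinate $u$ vanishing at $t$, over which $E$ is a sum of copies of the Kummer cover $u^{1/e_t}$.

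\emph{Step 1: every $e_t$ divides $\ell$.} There are resolved points arbitrarily near $t$, and there are resolved points outside $D_t$. Take a Galois cover $Y_1$ with points of positive genus above one point of each kind, for every $t$. The image of $S(Y_1)$ is connected, so it contains the skeleton of an annulus $A_t=\{r_1<|u|<r_2\}\subset D_t$. After shrinking $A_t$, each component of $Y_1|_{A_t}$ is a subannulus of the annulus of an edge of $S(Y_1)$.

There is a cover $Y_2\to Y_1$ that is a sum of Kummer covers of degree $\ell$ over each edge. Indeed, each component of the stable reduction, with its nodes removed, is hyperbolic. So it has a Galois cover of $\ell$-power degree whose inertia groups all have order $\ell$. Copies of these glue to a tame cover of the stable reduction, which lifts \cite[Thm. 7.7]{ABBR}.

A unit on an annulus with coordinate $s$ has the form $bs^d(1+g)$ with $|g|<1$. Hence $u$ has an $\ell$-th root on $Y_2|_{A_t}$, and $E$ splits there. Glue the pullback of $E$, taken outside the disks $|u|\le r_1$, to the trivial cover, taken above the disks $|u|<r_2$. By GAGA we get a cover $Y\to Y_2$. It maps to $E$ outside the disks $|u|\le r_1$, so it splits $E$ there.

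\emph{Step 2: the general case.} For each $t$ with $e_t>1$, fix a Galois cover $Q$ of $\bbP^1\setminus\{0,1,\infty\}$ with ramification indices $\ell,\ell,e_t$. Near $\infty$ it is a sum of Kummer covers of degree $e_t$. Fix an annulus $A_t\subset D_t$ around $t$. Since $t$ is not isolated in $P$, we may choose $t'\in P\setminus\{t\}$ so near $t$ that the pullback of $Q$ by $u/u(t')$ is a sum of copies of $u^{1/e_t}$ over $A_t$.

Glue copies of this pullback inside $A_t$ to copies of $E$ outside. The result is branched only at points of $P$, with indices $\ell$. Apply Step 1 to its Galois closure.
\end{proof}

\begin{lem}\label{zeros}
Let $T\subset P$ be finite and $c\in H^1(X\setminus T,\Q_p)$, with $\omega_c\ne0$. Then all zeros of $\omega_c$ lie in $P$.
\end{lem}
\begin{proof}
By Lemmas \ref{simple} and \ref{patch}, a simple zero of any such form is in the closure of the resolved points.

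Let $x\notin T$ be any zero of $\omega_c$. Choose $c_0\in H^1(X,\Z_p)$ with $\omega_{c_0}(x)\ne0$, and put $f=\omega_c/\omega_{c_0}$. This function is nonconstant. In a small punctured disk around $x$, a point $y$ with $f(y)=a\in\Q_p$ is a simple zero of $\omega_{c-ac_0}$. Since $f$ is open, these points form a set without isolated points that accumulates at $x$. So $x\in P$.
\end{proof}

\begin{prop}\label{dense}
If $C_X=C$, then $P=X(C)$.
\end{prop}
\begin{proof}
Call a nonconstant $f\in C(X)$ \emph{good} if $f^{-1}(\bbP^1(\Q_p))\subset P$. Let $W$ be the $\Q_p$-span of the forms $\omega_c$ with $c\in H^1(X,\Z_p)$, and of the forms $f^mdf$ with $f$ good and $m\geq0$. All poles of these forms lie in $P$.

The zeros of a nonzero $\eta\in W$ also lie in $P$. To see this, let $D$ be a closed disk disjoint from $P$. For good $f$ and small nonzero $\varepsilon\in\Q_p$, the divisor of $1+\varepsilon f$ is supported in $P$, and on $D$
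\[\dlog(1+\varepsilon f)=\sum_{m\ge0}(-1)^m\varepsilon^{m+1}f^mdf.\]
By induction on $m$, each $f^mdf$ is a uniform limit on $D$ of forms as in Lemma \ref{zeros}. Hence so is $\eta$. A nonzero limit of units of $\cO(D)$ is a unit, so $\eta$ has no zero in $D$.

Fix a nonzero holomorphic form $\omega\in W$. Let $V=W/\omega\subset C(X)$, and let $R$ be the $\Q_p$-algebra generated by $V$. By the above, each nonconstant element of $V$ is good. By polarization, $R$ is spanned by the powers of elements of $V$. Therefore $dR\subset W$. This has two consequences.
\begin{enumerate}
\item The derivation $\partial=d/\omega$ preserves $R$, and hence its fraction field $F$.
\item The zeros and poles of a nonconstant $g\in R$ lie in $P$, because $d(g^2)\in W$.
\end{enumerate}

Let $k=F\cap C$ be the field of constants of $(F,\partial)$. Elements of $F$ that are linearly dependent over $C$ have zero Wronskian, so they are dependent over $k$. Thus $F$ and $C$ are linearly disjoint over $k$.

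The compositum $FC$ contains all ratios of holomorphic forms, so it contains the function field of the canonical image of $X$. If $X$ is hyperelliptic, $\partial$ sends a nonconstant invariant function to a nonzero anti-invariant one. So $FC=C(X)$ in all cases.

It follows that $F\overline k$ is the function field of a model $X_0$ of $X$ over the algebraic closure $\overline k\subset C$. Every point of $X_0(\overline k)$ induces a nontrivial valuation on $F$, so it lies in $P$ by (2). Since $C_X=C$, the field $\overline k$ is dense in $C$. Hence $X_0(\overline k)$ is dense in $X(C)$, and $P$ is closed.
\end{proof}

\begin{proof}[Proof of Theorem \ref{rns}]
Assume $C_X=C$. Suppose first that $X$ is proper, and let $x$ be of type 2. We conclude as in \cite{L13}. Choose resolved points in three distinct components of $X\setminus\{x\}$, and a Galois cover $Y$ with points of positive genus above them. The image of $S(Y)$ is connected, so it contains $x$ and three branches at $x$. As $S(Y)$ is the full preimage of its image, the points above $x$ lie in $V(Y)$.

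If $X$ is affine, take a Galois cover $Y$ ramified at every cusp, with $\overline Y$ of genus at least $2$. All automorphisms of $\overline Y$ are defined over $C_{\overline Y}$. So $X$ is defined over that field, and $C_{\overline Y}=C$. Now $\RNS(\overline Y)$ implies $\RNS(Y)$ and $\RNS(X)$.

Conversely, let $b\in C\setminus C_X$, and let $f$ be a nonconstant function defined over $C_X$. Take a type 2 point $x$ at which $|f-b|$ is less than the distance from $b$ to $C_X$. At $x$, all residues of elements of $C_X(f)$ are constant. The same then holds for the function field over $C_X$ of any cover $Y$, at any point above $x$. Such a point is not in $V(Y)$, because $Y$ and its stable model are defined over $C_X$.
\end{proof}

\begin{cor}\label{dom}
Let $X/C$ be any hyperbolic curve with $\RNS(X)$. Then Lemma \ref{patch} holds for every finite $T\subset X(C)$.
\end{cor}
\begin{proof}
For proper $X$, use Proposition \ref{dense}. For affine $X$, take $Y$ as in the last proof, ramified enough that the pullback of $E$ is unramified at the cusps. Then apply the proper case to $\overline Y$.
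\end{proof}

\section{Lefschetz numbers of a Galois automorphism}

In this section $K$ is a valued field with $G_K\simeq\Z_q$, where $q$ is a prime that may equal $p$. Let $C$ be its completed algebraic closure, and let $X/K$ be a hyperbolic curve with $\RNS(X)$. Fix a prime $\ell\notin\{p,q\}$ and embeddings $\Z/p^n\hookrightarrow\overline\Q_\ell^\times$.

Let $Z$ be a connected cover of $X_C$, and let $\gamma\in\Pi_X$ normalize $\Delta_Z$. Then $\gamma$ acts on $Z$, with Lefschetz number
\[L(\gamma,Z)=\sum_i(-1)^i\operatorname{tr}\bigl(\gamma\mid H^i(\Delta_Z,\Q_\ell)\bigr).\]
More generally, let $U$ be a $\gamma$-stable finite union of components of the complement in $Z$ of finitely many points of type 1 or 2. Let $\cF$ be an equivariant $\overline\Q_\ell$-local system on $U$ with finite monodromy. We define $L(\gamma,U,\cF)$ in the same way, using \'etale cohomology \cite{Ber}, which is finite-dimensional since $\ell\ne p$. These numbers satisfy the Mayer--Vietoris formula. They vanish when $\gamma$ stabilizes no component of $U$.

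\begin{dfn}
Let $Y$ be a connected cover of $X_C$, and let $c\in H^1(Y,\Z_p)$.
\begin{enumerate}
\item The class $c$ is \emph{topological} if its torsors are topological coverings.
\item The class $c$ is \emph{inessential} if the following holds for every $n$. There are an open subgroup $\Pi_1\subset\Pi_X$ with $\Pi_1\cap\Delta_X=\Delta_Y$, and a character $\theta:\Pi_1\to\overline\Q_\ell^\times$ of finite order extending $c\bmod p^n$, such that $L(\gamma,Z)=0$ whenever $\gamma\in\Pi_1$, $\theta(\gamma)\neq1$, $\Delta_Z\subset\ker\theta$ and $\gamma$ normalizes $\Delta_Z$.
\end{enumerate}
\end{dfn}

The second notion depends only on the pair of groups $\Delta_X\subset\Pi_X$. The group $\Pi_1$ defines a model $Y_1$ of $Y$ over a finite extension $K_1$ of $K$, and $\theta$ is a local system on $Y_1$. The condition persists when $K_1$ is enlarged.

\begin{prop}\label{lefschetz}
A topological class is inessential. An inessential class $c$ satisfies $\omega_c=0$.
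\end{prop}

The first step extends the vanishing in the definition to branched covers.

\begin{lem}\label{branched}
Let $Y_1/K_1$ and $\theta$ be as in the definition of an inessential class, and let $\sigma$ generate $G_{K_1}$. Let $T$ be a finite, possibly empty, set of closed points of $Y_1$, none of them rational. Let $\cL$ be a rank one local system of finite order on $Y_1\setminus T$. Then
\[L(\sigma,Y\setminus T,\cL\otimes\theta)=L(\sigma,Y\setminus T,\cL).\]
\end{lem}
\begin{proof}
Let $B$ be a $\sigma$-stable union of disjoint small open disks around the geometric points of $T$. Every orbit of $\sigma$ on these disks has cardinality divisible by $q$. Let $U$ be the complement of a $\sigma$-stable union of smaller closed disks around the same points. By Mayer--Vietoris we may replace $Y\setminus T$ by $U$.

By Corollary \ref{dom}, there is a characteristic cover $Z\to Y$, of some degree $d$, that splits $\theta$ and splits $\cL$ over $U$. Averaging over the $d$ lifts $\gamma$ of $\sigma$ to $Z$ gives
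\[L(\sigma,U,\cL\otimes\theta)-L(\sigma,U,\cL)=\frac1d\sum_\gamma(\theta(\gamma)-1)\sum_{U_0}\epsilon(\gamma,U_0)\,L(\gamma,U_0).\]
Here $U_0$ runs over the $\gamma$-stable components of $Z|_U$, and $\epsilon(\gamma,U_0)$ is the eigenvalue of $\gamma$ on $H^0(U_0,\cL)$. So it suffices to show that $L(\gamma,U_0)=0$ when $\theta(\gamma)\ne1$.

Consider the graph whose vertices are the components of $Z|_U$ and of $Z|_B$, and whose edges are the components of $Z|_{U\cap B}$, oriented from $U$ to $B$. Let $v_0$ be the vertex $U_0$. The covering of this graph with group $H_1(\,\cdot\,,\Z/q)$ defines a cover $Z^*\to Z$. Its vertices above a vertex $v$ are the $1$-chains modulo $q$ with boundary $v-v_0$. The action of $\gamma$ on chains defines a lift $\gamma^*$ to $Z^*$.

Every $\gamma$-orbit of edges has cardinality divisible by $q$. So the boundary of an invariant chain has coefficient zero at $v_0$. Hence $\gamma^*$ fixes no edge, and it fixes only vertices above $v_0$, say $m\geq1$ of them. It is induced by an element of $\Pi_1$ on which $\theta$ takes the value $\theta(\gamma)$. Therefore
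\[0=L(\gamma^*,Z^*)=m\,L(\gamma,U_0).\qedhere\]
\end{proof}

\begin{proof}[Proof of Proposition \ref{lefschetz}]
Suppose that $c$ is topological. Extend $c\bmod p^n$ to a character $\theta$ of some $\Pi_1$, and let $Y_\theta\to Y$ be the connected cover it defines. Enlarge $K_1$ so that $\theta(\Pi_1)=\theta(\Delta_Y)$ and $\ker\theta$ acts trivially on $S(Y_\theta)$.

An element $\gamma$ with $\theta(\gamma)\neq1$ then acts on $S(Y_\theta)$ as a nontrivial deck transformation, hence without fixed points. The retraction onto the skeleton is equivariant, so $\gamma$ has no fixed point on $Y_\theta$ or on $Z$. In particular it stabilizes no vertex and no edge of $S(Z)$. Mayer--Vietoris for a covering of $Z$ by neighborhoods of the vertices gives $L(\gamma,Z)=0$.

Now suppose that $c$ is inessential and $\omega_c\neq0$. We will contradict Lemma \ref{branched}.

\emph{Step 1: choices.} There is an open disk $D=\{|u|<r\}\subset Y$, with $r<1$ in $p^\Q$, such that $c=\kappa(1+u)$ on a slightly larger disk. Choose $n$ so large that:
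\begin{itemize}
\item[(a)] $c\bmod p^n$ is nontrivial on every subdisk of $D$ of radius greater than $r/2$;
\item[(b)] $|(1+b)^{p^{n-1}}-1|<r$ whenever $|b|\le|p|^{1/2}$.
\end{itemize}
Take $K_1$ and $\theta$ for this $n$. Replacing $u$ by a close enough rational function over $\overline K$ does not change $\kappa(1+u)\bmod p^n$. After enlarging $K_1$, we may therefore assume that $D$ and $u$ are defined over $K_1$, and that $\theta|_D$ is the Kummer sheaf of $(1+u)^{1/p^n}$ over $K_1$.

We may also assume that $K_1$ contains $\mu_{4qp^n}$ and $\mu_{\ell^\infty}$; the latter is possible because $\ell\ne q$. Let $\sigma$ generate $G_{K_1}$. Then $L(\sigma,\bbP^1)=2$. Every element of $K_1$ is an $\ell$-th power, so $|K_1^\times|$ is dense in $\mathbb R_{>0}$.

\emph{Step 2: a test sheaf.} By Kummer theory, some $a\in K_1^\times$ is not a $q$-th power. Let $T_a$ be the closed point $z^q=a$ of $\bbP^1$. Let $\cL_a$ be the Kummer sheaf of $(1-az^{-q})^{1/q}$ on $\bbP^1\setminus T_a$, and put
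\[\lambda_a=L(\sigma,\bbP^1\setminus T_a,\cL_a).\]
The substitution $z\mapsto1/z$ and the identity $1-az^q=-az^q(1-a^{-1}z^{-q})$ give $\lambda_a=\zeta\lambda_{1/a}$, for a root of unity $\zeta\ne1$. So, after replacing $a$ by $1/a$ if necessary, $\lambda_a\neq2$.

Multiplying $a$ by a $q$-th power does not change $\lambda_a$. So we can place $\rho=|a|^{1/q}$ in any given open interval. The sheaf $\cL_a$ is trivial over $K_1$ on $|z|>p^2\rho$, and even on $|z|>\rho$ if $q\ne p$.

Suppose that $D_0\subset D$ is an open disk over $K_1$ with a coordinate $z$, that it contains $T_a$, and that $\cL_a$ is trivial on $\bbP^1$ outside a closed subdisk of $D_0$. Extend $\cL_a|_{D_0}$ trivially to a local system $\cL$ on $Y_1\setminus T_a$. It is algebraic by GAGA. For $\cF=1$ or $\cF=\theta$, put
\begin{align*}
e(\cF)&=L(\sigma,Y\setminus T_a,\cL\otimes\cF)-L(\sigma,Y,\cF)\\
&=L(\sigma,D_0\setminus T_a,\cL\otimes\cF)-L(\sigma,D_0,\cF).
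\end{align*}
The second equality is Mayer--Vietoris. The same computation on $\bbP^1$ gives $e(1)=\lambda_a-2$. By Lemma \ref{branched},
\begin{equation}\label{eq}
e(\theta)=e(1)\neq0.
\end{equation}

\emph{Step 3: the case $q=p$.} There is $b\in K_1$ with $|b|\le|p|^{1/2}$ such that $1+b$ is not a $p$-th power. Suppose not, and scale $a$ so that $|a|=|p|^s$ with $\frac12\le s\le\frac p{2p-2}$. Then $1+a=(1+y)^p$ with $y\in K_1$ and $|y|=|p|^{s/p}$. Hence $a=y^p(1+b)$ with $|b|\le|p|\,|y|^{1-p}\le|p|^{1/2}$. This makes $a$ a $p$-th power, a contradiction.

For such a $b$, put $u_0=(1+b)^{p^{n-1}}-1$. By (b), this is a rational point of $D$. Since $\mu_{p^n}\subset K_1$, the element $1+u_0$ is not a $p^n$-th power. So $\sigma$ acts on the stalk of $\theta$ at $u_0$ by some $\xi\ne1$.

Take for $D_0$ a disk around $u_0$ on which $\theta$ is geometrically constant. Take $z=u-u_0$, and take $\rho$ small. Then $e(\theta)=\xi e(1)$, contrary to \eqref{eq}.

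\emph{Step 4: the case $q\ne p$.} Take $D_0=D$, $z=u$ and $r/2<\rho<r$. The $q$ geometric points of $T_a$ are at mutual distance $\rho$. Let $W$ be the complement in $D$ of closed disks around them, all of the same radius in $(r/2,\rho)\cap p^\Q$. These disks are permuted cyclically by $\sigma$, so
\[e(\theta)=L(\sigma,W,\cL\otimes\theta)-L(\sigma,D,\theta).\]

Let $W_j$ be the preimage of $W$ in the torsor $w^{p^j}=1+u$. In these torsors the preimage of a disk is a union of disks. So $W_j$ is a union of open disks with closed disks removed. By (a), the group $\mu_p$ of the cover $W_n\to W_{n-1}$ stabilizes each of these open disks and each removed disk. Hence $W_n$ and $W_{n-1}$ have the same Euler characteristic.

The order of $\cL$ is prime to $p$, so $\chi(W_j,\cL)=\chi(W_j)$. Moreover $\cL$ is nontrivial on every component of $W_j$, so its cohomology is concentrated in degree $1$. Therefore $H^1(W_n,\cL)$ has the same dimension as its subspace of $\mu_p$-invariants $H^1(W_{n-1},\cL)$.

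The group $\mu_p$ acts on the summand $H^*(W,\cL\otimes\theta)$ of $H^*(W_n,\cL)$ by a nontrivial character. So this summand is zero. Likewise $H^*(D,\theta)=0$, since $\mu_p$ stabilizes each disk above $D$. Thus $e(\theta)=0$, contrary to \eqref{eq}.
\end{proof}

\section{Reconstruction of the Berkovich space}

Let $X/C$ be a hyperbolic curve with $\RNS(X)$, where $C$ is algebraically closed. Let $\widetilde X$ be a universal pro-cover. The group $\Delta_X$ acts on the compact space $|\widetilde X|=\varprojlim\overline Y$, where $Y$ runs over the pointed connected covers of $X$.

Let $D_x$ be the stabilizer of $x\in|\widetilde X|$. It is $\widehat\Z$ at a cusp. By \cite[Prop. 4.3]{L23}, it is trivial exactly when $x$ lies above $X(C)$, and it has a non-abelian pro-$\ell$ subquotient exactly when $x$ is of type 2.

For $x$ of type 2, let $I_x\subset D_x$ be the normal subgroup that acts trivially on the residue field. It is pro-$p$, because the value group at $x$ is divisible. It is nontrivial: apply Corollary \ref{dom} to the cover $f^{1/p}$, where the residue of $f$ at the image of $x$ in $X$ is not a $p$-th power.

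\begin{lem}\label{fixed}
Let $A\subset\Delta_X$ be a nontrivial closed pro-$p$ subgroup. Suppose that, for every $Y$, all topological classes in $H^1(Y,\Z_p)$ vanish on $A\cap\Delta_Y$. Then $A$ has exactly one fixed point in $|\widetilde X|$. In particular, a type 2 point $x$ is the only fixed point of $I_x$.
\end{lem}
\begin{proof}
For $Y$ Galois over $X$, let $\widehat Y$ be the limit of the topological Galois covers of $\overline Y$ of $p$-power degree. This space is compact and acyclic for \v Cech cohomology with coefficients in $\F_p$.

The group $A\cap\Delta_Y$ acts trivially on $\widehat Y$. Otherwise it would lie in $\Delta_{Z}$ for one of these covers $Z$, and would be detected by a topological class in $H^1(Z,\Z/p)$. Such a class lifts to a topological class over $\Z_p$, contrary to the hypothesis.

So $A$ acts on $\widehat Y$ through a finite $p$-group. By Smith's theorem \cite[Ch. III, \S7]{Bre}, the fixed set of a finite $p$-group acting on a compact $\F_p$-acyclic space is nonempty and connected. In the limit over $Y$, the fixed set $\Phi$ of $A$ in $|\widetilde X|$ is nonempty and connected.

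Suppose that $\Phi$ has two points. Choose $Y$ with $A\subset\Delta_Y$ in which their images are distinct. The image $\Phi_Y$ of $\Phi$ in $\overline Y$ is closed and connected, so it contains two type 2 points $y\ne z$. It does not meet $Y(C)$.

Choose $a\neq1$ in $A$, and a Galois cover $Y_1\to Y$ on which $a$ acts nontrivially. Fix a point of $\Phi$ above $y$, with image $y_1$ in $Y_1$. Then $a$ acts nontrivially on the completed residue field $\cH(y_1)$. By weak approximation and Krasner's lemma, $C(Y)$ has a finite Galois extension with completion $\cH(y_1)$ at $y$, in which $z$ splits completely. Let $E\to Y\setminus T$ be the corresponding cover.

By Corollary \ref{dom}, some Galois cover $Z\to Y$ dominating $Y_1$ splits $E$ over an open set $U\supset\Phi_Y\cap Y$. Since cusps are endpoints, $\Phi_Z\cap Z$ is connected. So it lies in one component $U_0$ of $Z|_U$. Choose a map $j:U_0\to E$ over $Y$. Then $j\circ a=g\circ j$ for a deck transformation $g$ of $E$. This $g$ fixes a point above $z$, so $g=1$. But then $a$ acts trivially on $\cH(y_1)$, a contradiction.
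\end{proof}

Let $X'/C'$ be a second such curve, and let $\alpha:\Delta_X\to\Delta_{X'}$ be an isomorphism. It matches covers $Y$ with covers $Y'$, and classes $c\in H^1(Y,\Z_p)$ with classes $c'\in H^1(Y',\Z_p)$.

\begin{dfn}
The isomorphism $\alpha$ is \emph{admissible} if, for all $Y$ and $c$, one has $\omega_c=0$ when $c'$ is topological, and $\omega_{c'}=0$ when $c$ is topological.
\end{dfn}

\begin{prop}\label{homeo}
An admissible $\alpha$ induces homeomorphisms $h_Y:Y\to Y'$ that map $Y(C)$ onto $Y'(C')$. They are compatible with all morphisms of covers, including deck transformations.
\end{prop}
\begin{proof}
\emph{Step 1: type 2 points.} Let $x\in|\widetilde X|$ be of type 2, and let $c\in H^1(Y,\Z_p)$ satisfy $\omega_c=0$. Then $c$ splits over an open disk whose boundary is the image of $x$. So the group of each torsor of $c$ acts freely on the branches above the branch of that disk. Inertia fixes every branch at its point, so $c$ vanishes on $I_x\cap\Delta_Y$.

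Hence Lemma \ref{fixed} applies to $\alpha(I_x)$, which has a unique fixed point $x'$. The group $\alpha(D_x)$ normalizes $\alpha(I_x)$, so $\alpha(D_x)\subset D_{x'}$. In particular $x'$ is of type 2. By symmetry, $\alpha^{-1}(D_{x'})\subset D_{x''}$ for some $x''$. As $I_x$ fixes $x''$, we have $x''=x$.

Thus $x\mapsto x'$ is an equivariant bijection with $\alpha(D_x)=D_{x'}$. It induces compatible bijections $h_Y$ between the type 2 points of $Y$ and of $Y'$.

\emph{Step 2: separation.} A type 2 point of a cover $Z$ lies in $V(Z)$ exactly when its decomposition groups have non-abelian image in the maximal pro-$\ell$ quotient of $\Delta_Z$. Two distinct vertices are adjacent exactly when suitable conjugates of these images intersect nontrivially \cite[Lem. 1.9]{HM}. So $h_Z$ preserves vertices and adjacency.

Let $T\subset Y$ be a finite set of type 2 points, and let $y,z\notin T$ be of type 2. Choose a Galois cover $Z\to Y$ in which all points above $T\cup\{y,z\}$ are vertices. Then $y$ and $z$ lie in the same component of $\overline Y\setminus T$ exactly when some lifts of them are joined by a chain of adjacent vertices, none above $T$. So $h_Y$ matches the components $U$ of $\overline Y\setminus T$ with the components $U'$ of $\overline Y'\setminus h_Y(T)$. As $T$ varies, these components form bases of the two topologies.

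\emph{Step 3: extension.} For $x\in\overline Y$, the closures of the sets $U'$ with $x\in U$ have a common point, by compactness. They cannot have two. Indeed, two points of $\overline Y'$ are separated by each of two disjoint finite sets $h_Y(T_1)$ and $h_Y(T_2)$ of type 2 points, and $x$ lies outside $T_1$ or outside $T_2$.

Call the common point $h_Y(x)$. This extends $h_Y$, and the extension is continuous by compactness. By symmetry and the density of type 2 points, it is a homeomorphism, compatible with morphisms of covers. It preserves stabilizers, so it maps $Y(C)$ onto $Y'(C')$. It also preserves cusps, which are the endpoints whose stabilizer is not pro-$p$.
\end{proof}

\section{Reconstruction of the function field}

\begin{prop}\label{algebraic}
For admissible $\alpha$, each $h_Y$ is induced by an isomorphism $Y\to Y'$.
\end{prop}
\begin{proof}
We may assume $Y=X$. Write $h=h_X$.

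\emph{Step 1: branched covers.} Let $T\subset X(C)$ be finite, and let $E$ be a cover of $X\setminus T$. Let $U$ be the complement of small closed disks around $T$. By Corollary \ref{dom}, some Galois cover $Z\to X$ splits $E$ over $U$.

The pullback of $E$ is then an equivariant topological covering of $Z|_U$. Transport it by $h_Z$, and descend it to a cover of $h(U)$. The result does not depend on $Z$. As the disks shrink, these covers glue to an analytic cover $E'$ of $X'\setminus h(T)$. It is algebraic, because in characteristic zero every finite \'etale analytic cover of an algebraic curve is algebraic \cite{Lut}.

By symmetry, $E\mapsto E'$ is an equivalence of categories. It gives isomorphisms
\[H^1(X\setminus T,\Z_p)\to H^1(X'\setminus h(T),\Z_p),\qquad c\mapsto c',\]
compatible with enlarging $T$. By construction, $c\bmod p^n$ splits over an open set $B$ if and only if $c'\bmod p^n$ splits over $h(B)$.

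\emph{Step 2: differential forms.} Let $c$ be unramified at $x\in X(C)$. On a small disk around $x$ with coordinate $u$, write $c=\kappa(\exp g)$ with $g(x)=0$. Let $r_n(c)$ be the radius of the largest open subdisk around $x$ over which $c\bmod p^n$ splits. The radius of convergence of $\exp$ gives
\[\lim_{n\to\infty}\frac{|p|^{n+1/(p-1)}}{r_n(c)}=\Bigl|\frac{\omega_c}{du}(x)\Bigr|.\]
The homeomorphism $h$ matches the small open disks around $x$ with those around $h(x)$, and preserves inclusions. Hence
\[|\omega_{c_1}(x)|<|\omega_{c_2}(x)|\quad\Longrightarrow\quad|\omega_{c'_1}(hx)|\le|\omega_{c'_2}(hx)|.\]
The same holds with $X$ and $X'$ exchanged.

Let $\Omega$ be the space of all forms $\omega_c$ with $c\in H^1(X\setminus T,\Q_p)$, for varying $T$. It contains $\dlog f$ for every $f\in C(X)^\times$. Define $\Omega'$ likewise. Apply the implication above after multiplying $c_1$ and $c_2$ by powers of $p$. We find that $\omega_c\mapsto\omega_{c'}$ is a well-defined $\Q_p$-linear bijection $\Omega\to\Omega'$. We write it $\omega\mapsto\omega'$. It preserves regularity and vanishing at each point. For forms regular at $x$, with $\omega_2(x)\ne0$, it satisfies
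\begin{equation}\label{bound}
p^{-1}\Bigl|\frac{\omega_1}{\omega_2}(x)\Bigr|\le\Bigl|\frac{\omega'_1}{\omega'_2}(hx)\Bigr|\le p\Bigl|\frac{\omega_1}{\omega_2}(x)\Bigr|.
\end{equation}

\emph{Step 3: analytic functions.} Let $D$ be a small closed disk around a point of $X(C)$. We may assume that $D'=h(D)$ is a closed disk, that both disks have a rational function as coordinate, and that some $\omega_0\in\Omega$ is invertible on $D$.

For $f\in C(X)$ regular on $D$ we have $df=\lim_m p^{-m}\dlog(1+p^mf)$. So the functions $\omega/\omega_0$, with $\omega\in\Omega$ regular on $D$, are dense in $\cO(D)$. The same holds on $D'$. By \eqref{bound}, the map $\omega/\omega_0\mapsto\omega'/\omega'_0$ extends to a $\Q_p$-linear bijection $\mu:\cO(D)\to\cO(D')$. It satisfies $\mu(1)=1$ and
\[p^{-1}|g(x)|\le|\mu(g)(hx)|\le p|g(x)|\qquad(x\in D(C)).\]

We claim that $\mu$ is multiplicative. Fix $g\in\cO(D)$ and put $M(\varphi)=\mu(g\,\mu^{-1}(\varphi))$. There is a constant $B$ such that $|M(\varphi)(y)|\le B|\varphi(y)|$ for all $\varphi\in\cO(D')$ and $y\in D'(C')$.

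Fix $y$, and identify $D'$ with the unit disk by a coordinate $t$ vanishing at $y$. For $b\in C'$ with $|b|\le1$, the function $M(t-b)$ vanishes at $t=b$, and $M(b)$ has sup norm at most $B|b|$. Therefore
\[M(b)(0)=M(b)(b)+O(|b|^2)=M(t)(b)+O(|b|^2)=\beta b+O(|b|^2),\]
where $\beta$ is the derivative of $M(t)$ at $0$. Replacing $b$ by $p^mb$ and letting $m\to\infty$ gives $M(b)(0)=\beta b$ for all $b\in C'$.

Since $M(\varphi)(y)$ depends only on $\varphi(y)$, we get $M(\varphi)(y)=M(1)(y)\,\varphi(y)$. So $M$ is multiplication by $M(1)=\mu(g)$, which proves the claim.

The nonzero constants of $\cO(D)$ are the units that have $p^n$-th roots for all $n$, because $\dlog$ is bounded on $\cO(D)^\times$. Hence $\mu$ restricts to an isomorphism $C\to C'$. It is continuous and fixes $p$, so it is isometric.

\emph{Step 4: rational functions.} On fraction fields, $\mu$ sends $\omega_1/\omega_2$ to $\omega'_1/\omega'_2$ whenever $\omega_1,\omega_2\in\Omega$ are regular on $D$ and $\omega_2\ne0$.

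Take two disks as in Step 3, and a nonconstant $g\in C(X)$ regular on both. For large $m$, the functions $f=p^{-1}+p^mg$ and $f+1$ are invertible on both disks, and
\[\frac f{f+1}=\frac{\dlog(f+1)}{\dlog f}.\]
Such functions $g$ generate $C(X)$ as a field. So $\mu$ maps $C(X)$ into $C'(X')$, by a map that does not depend on $D$. By symmetry this map is bijective. It sends functions regular on $D$ and vanishing at $x\in D(C)$ to functions vanishing at $h(x)$. The resulting isomorphism $\overline X\to\overline X'$ therefore agrees with $h$ on $X(C)$, and by density on all of $X$.
\end{proof}

\begin{thm}\label{rigid}
Let $X/C$ and $X'/C'$ satisfy resolution of non-singularities. Every admissible isomorphism $\Delta_X\to\Delta_{X'}$ is induced by a unique isomorphism $\widetilde X\to\widetilde X'$ lying over an isomorphism $X\to X'$.
\end{thm}
\begin{proof}
First, a nonconstant map of curves over an isometric isomorphism of base fields is determined by its effect on $C$-points. Indeed, suppose that two such maps, over $\psi_1$ and $\psi_2$, agree on points. Pulling back a nonconstant function gives rational functions $f_1,f_2$ with $\psi_2^{-1}\psi_1\circ f_1=f_2$. So $\psi_2^{-1}\psi_1$ is analytic on some disk. Being additive, it is $C$-linear, hence the identity. The two maps then coincide.

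The isomorphisms of Proposition \ref{algebraic} are therefore compatible with morphisms of covers. Their limit is $\alpha$-equivariant, which proves existence.

For uniqueness, consider an automorphism of $\widetilde X$ that lies over an automorphism of $X$ and commutes with $\Delta_X$. It fixes the unique fixed point of each $I_x$. By density it fixes all points, so it is the identity.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $\alpha\in\Isom^\Delta(\Pi_X,\Pi_{X'})$. The group $G_K$ is nontrivial. It is torsion-free, because $-1$ is a sum of squares in $\Q_p$. So it contains a closed subgroup isomorphic to $\Z_q$ for some prime $q$.

Extend scalars to the completed fixed fields of this subgroup and of its image in $G_{K'}$. The restriction of $\alpha$ preserves inessential classes, since their definition is group-theoretic. By Proposition \ref{lefschetz}, $\alpha|_{\Delta_X}$ is admissible. By Theorem \ref{rigid}, it is induced by an isomorphism $\varphi$ between the universal pro-covers of $X_C$ and $X'_{C'}$.

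For $\gamma\in\Pi_X$, the automorphisms $\varphi\gamma\varphi^{-1}$ and $\alpha(\gamma)$ induce the same automorphism of $\Delta_{X'}$. By uniqueness they are equal. So $\varphi$ is equivariant for all of $\Pi_X$.

By the Ax--Sen--Tate theorem, the invariants of $G_K$ in $C$ and in $C(X)$ are $K$ and $K(X)$, and likewise for $X'$. Hence $\varphi$ descends to an isomorphism $X\to X'$ inducing $\alpha$. This proves surjectivity. Injectivity follows from the uniqueness in Theorem \ref{rigid}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{gt}]
Let $X=\bbP^1\setminus\{0,1,\infty\}$. The automorphism group of $X_{\bbC_p}$ is $G_{\Q_p}\times S_3$. It embeds in $\Out(\Delta_X)$ by Theorems \ref{rns} and \ref{rigid}.

Suppose that $\alpha\sigma\alpha^{-1}=\sigma'$, with $\sigma,\sigma'\in G_{\Q_p}$ nontrivial. Let $K$ and $K'$ be their fixed fields in $\bbC_p$. Since $\Delta_X$ has trivial center, $\Pi_{X_K}$ is the preimage of $G_K$ in $\Aut(\Delta_X)$, and likewise for $K'$. So a lift of $\alpha$ extends to an isomorphism $\Pi_{X_K}\to\Pi_{X_{K'}}$. By Theorem \ref{main}, $\alpha$ comes from an automorphism of $X_{\bbC_p}$.

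If $\alpha$ lies in the Grothendieck--Teichm\"uller group, it preserves each of the three conjugacy classes of cuspidal inertia subgroups. Its component in $S_3$ is then trivial.
\end{proof}

\begin{proof}[Proof of Corollary \ref{temp}]
The tempered fundamental group is invariant under extensions of algebraically closed valued fields \cite{L10}. This gives one implication. For the other, it lets us assume $C=C_X$ and $C'=C_{X'}$, so that both curves satisfy resolution of non-singularities.

The topological classes of a cover $Y$ form the $\Z_p$-span of the continuous homomorphisms $\pi_1^{\mathrm{temp}}(Y)\to\Z$. Their Hodge--Tate forms vanish. So the profinite completion of an isomorphism of tempered groups is admissible, and Theorem \ref{rigid} applies.
\end{proof}

\end{document}
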